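\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bd}{\partial}
\newcommand{\mH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cI}{\mathcal{I}}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Reg}{Reg}
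\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Cohom}{Cohom}

\title[Generic equidistribution in all dimensions]{Generic equidistribution of equivariant minimal hypersurfaces in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let a compact Lie group $G$ act on a closed manifold $M^{n+1}$ with cohomogeneity at least $3$. We prove that a generic $G$-invariant metric admits an equidistributed sequence of $G$-invariant minimal hypersurfaces with optimal regularity, whatever the dimensions of $M$ and of the orbits. For trivial $G$, this extends the density theorem of Irie--Marques--Neves and the equidistribution theorem of Marques--Neves--Song to all dimensions. When $\bd M\neq\emptyset$ and $n+1\leq 7$, we prove generic equidistribution of $G$-invariant free boundary minimal hypersurfaces and of their boundaries.
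\end{abstract}

\keywords{Minimal hypersurfaces, equidistribution, equivariant min-max theory, Allen--Cahn equation, Weyl law}
\subjclass[2020]{53A10, 53C42, 58E05}
\maketitle

\section{Introduction}

\subsection{Closed minimal hypersurfaces}
By the work of Almgren, Pitts \cite{Pitts} and Schoen--Simon \cite{SS}, every closed Riemannian manifold $M^{n+1}$, $n\geq2$, contains a minimal hypersurface with \emph{optimal regularity}: it is smooth and embedded off a closed set of Hausdorff dimension at most $n-7$. For $3\leq n+1\leq 7$ much more is known. Song \cite{Song} proved Yau's conjecture that there are infinitely many. Using the Weyl law of Liokumovich--Marques--Neves \cite{LMN}, Irie--Marques--Neves \cite{IMN} showed that their union is dense for a generic metric, and Marques--Neves--Song \cite{MNS} found an equidistributed sequence. Gaspar--Guaraco \cite{GG2} gave Allen--Cahn proofs of the last two results, and De Rosa--Halavati \cite{DH} recently obtained an anisotropic variant on the Grassmann bundle for $n+1\le 6$.

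The proofs of generic density and equidistribution rely on White's theory \cite{White} of the space of smooth minimal hypersurfaces. The generic regularity theorem of Y.~Li and Zhihan Wang \cite{LW} carries the low-dimensional picture over to dimension $8$. For $n+1\geq 9$, the best result we know of is Y.~Li's theorem \cite{Li} that a generic metric has infinitely many minimal hypersurfaces with optimal regularity. His argument gives density only under an additional hypothesis on the set of their areas.

\subsection{Free boundary minimal hypersurfaces}
Let $\bd M\neq\emptyset$ and $3\leq n+1\leq7$. Generic density of free boundary minimal hypersurfaces (FBMHs) is due to Guang--Li--Wang--Zhou \cite{GLWZ}. Generic density of their boundaries in $\bd M$ is due to Zhichao Wang \cite{ZWang}.

\subsection{Equivariant minimal hypersurfaces}
Let a compact Lie group $G$ act smoothly on a compact connected manifold $M^{n+1}$, with
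\[\Cohom(G):=\min_{x\in M}{\rm codim}(G\cdot x)=l+1\geq 3 .\]
Let $\Gamma^G$ be the space of smooth $G$-invariant metrics with the $C^\infty$ topology. A property is \emph{generic} if it holds on a residual subset of $\Gamma^G$. Tongrui Wang \cite[Theorem 1.2]{Wang} proved generic density of $G$-invariant minimal hypersurfaces, and of their boundaries, if
\begin{align}
\tag{\dag}\label{dag}&\text{$\bd M=\emptyset$ and ${\rm codim}(G\cdot x)\leq 7$ for all $x\in M$; or}\\
\tag{\ddag}\label{ddag}&\text{$\bd M\neq\emptyset$ and $n+1\leq 7$.}
\end{align}
For general closed $M$ he obtained generically infinitely many, and he conjectured generic equidistribution \cite[Remark 1.6]{Wang}. See \cite{XLW} for later work on infinite existence, and Caju--Gaspar--Marx-Kuo \cite{CGM} for the equivariant Allen--Cahn theory.

We prove this conjecture in both cases, and we remove the dimension restriction in the closed case. For $g\in\Gamma^G$ and $x$ in the union $M^{prin}$ of the principal orbits, put $\vartheta_g(x):=\mH^{n-l}(G\cdot x)$. Define
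\[
\cV(g):=\int_M\vartheta_g^{1/l}\,d\vol_g,\qquad d\mu_g:=\cV(g)^{-1}\vartheta_g^{1/l}\,d\vol_g .
\]
For a symmetric $2$-tensor $\theta$, let $\Tr^v\theta$ and $\Tr^h\theta$ be its traces on the tangent and normal spaces of the principal orbits. Set
\[
\Lambda_g(\theta):=\int_M\Big(\Tr^v\theta+\frac{l}{l+1}\Tr^h\theta\Big)d\mu_g,\qquad \Sigma[\theta]:=\int_\Sigma\Tr_\Sigma\theta\,d\mH^n .
\]
A sequence of hypersurfaces $\Sigma_j$ is \emph{equidistributed} if
\begin{equation}\label{eq:equi}
\lim_{q\to\infty}\frac{\sum_{j\leq q}\Sigma_j[\theta]}{\sum_{j\leq q}\Area(\Sigma_j)}=\Lambda_g(\theta)\qquad\text{for every continuous }\theta .
\end{equation}
As in \cite{MNS}, repetitions are allowed. Taking $\theta=fg/n$ gives
\begin{equation}\label{eq:scalar}
\lim_{q\to\infty}\frac{\sum_{j\leq q}\int_{\Sigma_j}f}{\sum_{j\leq q}\Area(\Sigma_j)}=\int_Mf\,d\mu_g\qquad\text{for every }f\in C^0(M).
\end{equation}
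The projection of $\mu_g$ to $M^{prin}/G$ is the normalized volume of the metric $\vartheta_g^{2/l}g_{M/G}$, so \eqref{eq:scalar} is the conjectured statement. It implies that $\bigcup_j\Sigma_j$ is dense.

In a closed manifold, a \emph{minimal $G$-hypersurface} will mean a $G$-invariant stationary hypersurface with optimal regularity. It is \emph{$G$-connected} if its image in $M/G$ is connected.

\begin{theorem}\label{thm:main}
Let $M^{n+1}$ be closed and connected, and let $\Cohom(G)\geq3$. A generic $g\in\Gamma^G$ admits an equidistributed sequence of $G$-connected minimal $G$-hypersurfaces. In particular, the union of the minimal $G$-hypersurfaces is dense in $M$.
\end{theorem}

The singular set is a union of orbits of codimension at least $8$, so under \eqref{dag} these hypersurfaces are smooth. For $n+1\geq9$, even the density statement with trivial $G$ appears to be new. The method also gives a statement about every metric.

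\begin{theorem}\label{thm:closing}
Let $M$ and $G$ be as in Theorem \ref{thm:main}. Let $g\in\Gamma^G$, and let $\psi\geq0$ be a smooth $G$-invariant function, $\psi\not\equiv0$. For all $s\in\R$ with at most one exception, $(M,e^{2s\psi}g)$ contains a minimal $G$-hypersurface that meets $\spt\psi$.
\end{theorem}

\begin{theorem}\label{thm:boundary}
Let $M$ be compact and connected, with $\Cohom(G)\geq3$ and \eqref{ddag}. A generic $g\in\Gamma^G$ admits an equidistributed sequence of smooth, properly embedded, $G$-connected, $G$-invariant FBMHs $\Sigma_j$. Moreover, for every $f\in C^0(\bd M)$,
\begin{equation}\label{eq:bdry}
\lim_{q\to\infty}\frac{\sum_{j\leq q}\int_{\bd\Sigma_j}f}{\sum_{j\leq q}\Area(\Sigma_j)}=\frac{l}{(l+1)\cV(g)}\int_{\bd M}f\,\vartheta_g^{1/l}\,d\mH^n .
\end{equation}
\end{theorem}

\begin{remark}
The hypothesis $\Cohom(G)\geq3$ cannot be dropped for embedded hypersurfaces. On a positively curved $2$-sphere the simple closed geodesics have bounded length, so for a bumpy metric there are only finitely many. We do not treat the case $\bd M\neq\emptyset$, $n+1\geq8$. There our method would need optimal boundary regularity for Allen--Cahn limit interfaces; see \cite{LPS} for progress on this. Nor do we claim that the $\Sigma_j$ realize the widths.
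\end{remark}

\subsection{Key ingredients}
Suppose that Theorem \ref{thm:main} fails. By the Hahn--Banach theorem there is then a direction $\theta$ in which $\cV$ increases, while all minimal $G$-hypersurfaces of the generic metrics in some open set lose area. The Weyl law gives a contradiction once we know that the widths do not increase in this direction. The difficulty is that the exceptional metrics may fill a set of positive measure on a segment. In low dimensions one perturbs a hypersurface of an exceptional metric to a nondegenerate one, which then persists. We know of no such tool for singular hypersurfaces.

Our substitute is Proposition \ref{prop:key}. It deforms sweepouts across a cube of metrics $g_t=e^{2\sum t_j\psi_j}g$, $t\in[0,1]^L$, using information only at the vertices. We let the metric flow together with the sweepout, for the functional
\[
F(u,\tau)=E_{\eps,g_t}(u)-\eta\sum_{j=1}^L\tau_j,\qquad t_j=\frac1{1+e^{-\tau_j}},
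\]
where $E_{\eps,g}$ is the Allen--Cahn energy. As $\eps,\eta\to0$, critical points of $F$ of bounded index converge to a minimal hypersurface that meets every $\spt\psi_j$. For each $j$, either $t_j\in\{0,1\}$ or $\psi_j$ vanishes on this hypersurface. It is therefore minimal for one of the $2^L$ vertex metrics, all of which can be taken generic.

The compact classes of hypersurfaces that we use are modeled on those of \cite{Li,Wang}. Separation arguments have been used for equidistribution before, for instance in \cite{AM}. Theorem \ref{thm:boundary} does not use Proposition \ref{prop:key}. Its proof follows the scheme of \cite{IMN,MNS}, with a Sard-type lemma in place of transversality.

\subsection{Outline}
Section \ref{sec:prelim} collects the regularity and compactness results we need. Section \ref{sec:weyl} gives the Weyl law for the equivariant Allen--Cahn widths, and Section \ref{sec:deform} contains the deformation arguments. Theorems \ref{thm:main} and \ref{thm:closing} are proved in Section \ref{sec:closed}, and Theorem \ref{thm:boundary} in Section \ref{sec:fb}.

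\section{Preliminary}\label{sec:prelim}

Until the end of Section \ref{sec:closed}, $M$ is closed unless we say otherwise. Metrics belong to $\Gamma^G$ and converge smoothly. The prefix ``$G$-'' means $G$-invariant.

If $\theta$ is $G$-invariant, then $\Tr^v\theta$ is constant on orbits, and the derivative of $\vartheta_g$ in the direction $\theta$ is $\frac12\vartheta_g\Tr^v\theta$. Hence, for any smooth path $g_s$ in $\Gamma^G$ with $g_0=g$ and velocity $\theta$ at $s=0$,
\begin{equation}\label{eq:dV}
\frac{d}{ds}\Big|_{s=0}\cV(g_s)=\frac{l+1}{2l}\,\cV(g)\,\Lambda_g(\theta).
\end{equation}
This also holds when $\bd M\ne\emptyset$. Note that $\Lambda_g(\theta)$ is continuous in $g$, and that $\Lambda_g(g)=n$.

\subsection{Varifolds and stability}
For an $n$-varifold $V$ we write $V[\theta]:=\int\Tr_S\theta\,dV(x,S)$ and $\|V\|(f):=\int f\,d\|V\|$. Suppose that $g_k\to g$, and that $V_k$ are $g_k$-stationary integral varifolds of bounded mass. By Allard's compactness theorem, a subsequence converges to a $g$-stationary integral varifold. By the monotonicity formula, the supports converge in the Hausdorff sense, and the limit is nonzero if the $V_k$ are. We use these facts without further comment.

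A stationary integral varifold $V$ is \emph{regular} in an open set $U$ if $\Sing V\cap U$ has Hausdorff dimension at most $n-7$ (and is empty if $n\leq6$). It is \emph{stable} in $U$ if
\[
\int_{\Reg V}\big(|{\rm II}|^2+\Ric(\nu,\nu)\big)\varphi^2\leq\int_{\Reg V}|\nabla\varphi|^2\qquad\text{for all }\varphi\in C^1_c(\Reg V\cap U).
\]
We need the following three results.
\begin{itemize}
\item[(R1)] If $V_k\to V$ as above and each $V_k$ is regular and stable in $U$, then so is $V$ (\cite[Theorem 2]{SS}; see also \cite[\S2.2]{Li}).
\item[(R2)] If $V$ is stable in $U$ and $\mH^{n-1}(\Sing V\cap U)=0$, then $V$ is regular in $U$ (\cite[Theorem 18.1]{Wic}).
\item[(R3)] If $V$ is regular in $M$, then each connected component of $\spt V$ has connected regular part (\cite[Theorem A]{Ilm}).
\end{itemize}

\begin{definition}
For $p\geq1$ and $A>0$, let $\cS_{p,A}(g)$ be the set of $g$-stationary integral $G$-varifolds $V$ with $\|V\|(M)\leq A$ and the following property: among any $p+1$ pairwise disjoint open $G$-sets, there is one in which $V$ is regular and stable.
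\end{definition}

\begin{lemma}\label{lem:class}
\begin{itemize}
\item[(i)] Each $V\in\cS_{p,A}(g)$ is a finite sum $\sum m_i|\Sigma_i|$, where the $\Sigma_i$ are disjoint $G$-connected minimal $G$-hypersurfaces, called its \emph{$G$-components}. Every partial sum lies in $\cS_{p,A}(g)$. Every stationary integral $G$-varifold supported in $\spt V$ is a combination of the $|\Sigma_i|$.
\item[(ii)] If $g_k\to g$ and $V_k\in\cS_{p,A}(g_k)$, then a subsequence converges to some $V\in\cS_{p,A}(g)$.
\item[(iii)] If $V\in\cS_{p,A}(g)$ and $g'-g$ vanishes to second order on $\spt V$, then $V\in\cS_{p,A}(g')$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Distinct orbits have disjoint tubular neighborhoods, so $V$ is regular near all but at most $p$ orbits. Let $O$ be one of the remaining orbits. Since $\Reg V$ is $G$-invariant, $O\subset\Sing V$. We claim that $V$ is stable in a small tube around $O$. Indeed, test functions are supported away from $O$, so otherwise we could find $p+1$ disjoint annuli around $O$ in each of which $V$ is unstable. As $\dim O\leq n-l\leq n-2$, (R2) applies in the tube. Thus $V$ is regular in $M$. The other assertions follow from (R3) and the constancy theorem.

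(ii) Let $V$ be a subsequential limit. Given $p+1$ disjoint open $G$-sets, infinitely many $V_k$ are regular and stable in the same one. Now apply (R1).

(iii) Mass, stationarity and stability involve only the $2$-jet of the metric along $\spt V$.
\end{proof}

\subsection{The Allen--Cahn energy}
Fix a smooth even function $W$ that is a positive multiple of $(1-s^2)^2$ on $[-1,1]$ and has $W''$ between two positive constants for $|s|\geq1$. Normalize it by $\int_{-1}^1\sqrt{2W}=1$. Let $H$ be the space of $G$-invariant functions in $H^1(M)$, with a fixed Hilbert norm, and put
\[
E_{\eps,g}(u):=\int_Me_\eps(u)\,d\vol_g,\qquad e_\eps(u):=\frac\eps2|\nabla u|^2+\frac{W(u)}{\eps}.
\]
The following facts are standard. The functional $E_{\eps,g}$ is even and $C^2$ on $H$, also jointly in the parameters of a smooth finite-dimensional family of metrics. Its gradient is globally Lipschitz and its Hessian is Fredholm. Its critical points are smooth solutions of the Allen--Cahn equation with $|u|\leq1$. It satisfies the Palais--Smale condition, also along a convergent sequence of metrics.

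The derivative of the energy with respect to the metric in a direction $\theta$ is
\begin{equation}\label{eq:stress}
\bd_\theta E_{\eps,g}(u)=\frac12\int_M\big(e_\eps(u)\Tr_g\theta-\eps\,\theta(\nabla u,\nabla u)\big)\,d\vol_g .
\end{equation}
In particular,
\begin{equation}\label{eq:conf}
0\leq\bd_{2\psi g}E_{\eps,g}(u)\leq(n+1)(\max\psi)\,E_{\eps,g}(u)\qquad\text{if }\psi\geq0 .
\end{equation}

\begin{theorem}\label{thm:conv}
Let $g_k\to g$ and $\eps_k\to0$, and let $u_k\in H$ be critical points of $E_{\eps_k,g_k}$ with energy at most $A$. After passing to a subsequence, there is a $g$-stationary integral $G$-varifold $V$ such that
\[
E_{\eps_k,g_k}(u_k)\to\|V\|(M),\qquad\bd_{\theta_k}E_{\eps_k,g_k}(u_k)\to\tfrac12V[\theta]\quad\text{whenever $\theta_k\to\theta$ uniformly}.
\]
If each $u_k$ has Morse index at most $p$ in $H$, then $V\in\cS_{p,A}(g)$.
\end{theorem}

\begin{proof}
We use the theorems of Hutchinson--Tonegawa \cite{HT}, Tonegawa--Wickramasekera \cite{TW} and Guaraco \cite{Gua}, in the form for converging metrics stated in \cite[Theorem 2.5 and the discussion following it]{Man}. They give three facts. The level set varifolds of $u_k$, weighted by $\eps_k|\nabla u_k|^2$, subconverge to a stationary integral varifold $V$. The discrepancy $\frac{\eps_k}2|\nabla u_k|^2-W(u_k)/\eps_k$ tends to $0$ in $L^1$. Finally, $V$ is regular and stable in every open set in which the $u_k$ are stable. The two limits follow from the first two facts and \eqref{eq:stress}.

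Assume the index bound, and take $p+1$ disjoint open $G$-sets. Along a subsequence there is one of them, $U$, in which the second variation at $u_k$ is nonnegative on $G$-invariant test functions. Let $\varphi\in C_c^1(U)$ be arbitrary. Replacing $\varphi$ by $(\int_G\varphi^2\circ\gamma\,d\gamma)^{1/2}$ preserves $\int W''(u_k)\varphi^2$ and does not increase $\int|\nabla\varphi|^2$. So $u_k$ is stable in $U$, and the third fact applies. (Compare \cite[Theorem 1.1]{CGM}.)
\end{proof}

\section{Weyl law for the equivariant Allen--Cahn widths}\label{sec:weyl}

Let $X$ be a compact metric space with a free involution. Let $w\in H^1(X/\Z_2;\Z_2)$ be the class of the double cover, in \v Cech cohomology. A \emph{$p$-family} is an odd continuous map $u:X\to H$ with $w^p\neq0$. Following \cite{GG1,CGM}, define
\[
c_{\eps,p}(g):=\inf_{u\text{ a $p$-family}}\ \max_{X}E_{\eps,g}\circ u,\qquad\ell_p(g):=\limsup_{\eps\to0}c_{\eps,p}(g).
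\]
If $\lambda^{-2}g\leq g'\leq\lambda^2g$, then $E_{\eps,g'}\leq\lambda^{n+3}E_{\eps,g}$. Since $\ell_p$ is finite by Lemma \ref{lem:upper} below, it is continuous on $\Gamma^G$.

The infimum does not change if $X$ is required to be a finite complex of dimension at most $p$. To see this, take a fine finite cover of $X$ that is permuted by the involution, with each member disjoint from its image. There is an odd map from $X$ to the nerve, so $w^p\neq0$ on the nerve and on its $p$-skeleton. Affine interpolation of values of $u$ maps this skeleton into a small neighborhood of $u(X)$.

We also recall the $(G,p)$-width $\omega_p^G(g)$ of \cite{Wang}. Consider flat continuous families of mod $2$ relative boundaries of $G$-invariant Caccioppoli sets, with no concentration of mass on orbits. Such a family is a \emph{$(G,p)$-sweepout} if it detects the $p$-th power of the class of the double cover $\Omega\mapsto\bd\Omega$. Then $\omega_p^G(g)$ is the infimum of the maximal mass over all $(G,p)$-sweepouts.

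\begin{theorem}[{\cite[Theorem 1.5, Proposition 3.8, Theorem 3.14]{Wang}}]\label{thm:wang}
Let $M$ be compact and connected, possibly with boundary, and let $a(l)>0$ be the constant in the Weyl law of \cite{LMN}.
\begin{itemize}
\item[(i)] $\lim_{p\to\infty}p^{-\frac1{l+1}}\omega_p^G(g)=a(l)\cV(g)^{\frac l{l+1}}$.
\item[(ii)] $\omega_p^G(g)$ can be computed with sweepouts that are continuous in the mass norm.
\item[(iii)] Under \eqref{ddag}, $\omega^G_p(g)=\sum m_i\Area(\Sigma_i)$ for positive integers $m_i$ and finitely many disjoint smooth almost properly embedded $G$-invariant FBMHs $\Sigma_i$.
\end{itemize}
\end{theorem}

In fact $\ell_p=\omega_p^G$ by Dey \cite{Dey} for trivial $G$, and by \cite{CGM}, where the cohomogeneity is assumed to be at most $7$. We give a short proof, valid for any cohomogeneity, of what we need. The use of mollification for upper bounds is in the spirit of \cite{Pol}.

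\begin{lemma}\label{lem:upper}
$\ell_p(g)\leq\omega_p^G(g)$.
\end{lemma}

\begin{proof}
Fix $\delta>0$. Choose $R>0$ and a smooth odd function $q:\R\to[-1,1]$ with $q=1$ on $[R/2,\infty)$ and $e_q:=\int(q'^2/2+W(q))\leq1+\delta$. Let $\rho$ be a smooth radial function that is positive on the open unit ball of $\R^{n+1}$ and zero outside it. For a Caccioppoli set $\Omega$, let $m_r\Omega(x)$ be the average of $1_\Omega-1_{M\setminus\Omega}$ with the weight $\rho(\dist(x,\cdot)/r)$.

For the Euclidean half-space $\{z>0\}$ and $r=1$, this average is an odd function $m(z)$ with $m'>0$ on $(-1,1)$. So $\Psi:=q(R\,m^{-1}(\cdot))$ is smooth and odd on $[-1,1]$, and constant near $\pm1$. Put
\[
r=R\eps,\qquad u_{\eps,\Omega}:=\Psi(m_r\Omega).
\]
For the half-space this is $q(z/\eps)$. In general, $u_{\eps,\Omega}\in H$ if $\Omega$ is $G$-invariant. It depends continuously on $\Omega\in L^1$, and it changes sign when $\Omega$ is replaced by its complement.

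The quantity $\eps\,e_\eps(u_{\eps,\Omega})$ is a smooth even function of the bounded pair $(m_r\Omega,\,r\nabla m_r\Omega)$. Let $D=\Omega\triangle\Omega'$ and $B=B_r(x)$, and write $P$ for perimeter. Comparing $\Omega$ with $\Omega'$ and with its complement, and using the relative isoperimetric inequality, we get
\begin{equation}\label{eq:lip}
\big|e_\eps(u_{\eps,\Omega})-e_\eps(u_{\eps,\Omega'})\big|(x)\leq\frac{C\min\{\vol(B\cap D),\vol(B\setminus D)\}}{\eps\,r^{n+1}}\leq\frac{C\,P(D;B)}{r^{n+1}},
\end{equation}
with $C$ independent of $\eps$. Integrating in $x$ shows that $E_{\eps,g}(u_{\eps,\Omega})$ is a Lipschitz function of $\bd\Omega$ in the mass norm, uniformly in $\eps$.

By \eqref{eq:lip} with $\Omega'=\emptyset$ and by Fubini's theorem,
\[
E_{\eps,g}(u_{\eps,\Omega})=\int_{\bd^*\Omega}\int_{B_r(y)}\frac{e_\eps(u_{\eps,\Omega})(x)}{P(\Omega;B_r(x))}\,dx\,d\mH^n(y),
\]
and the integrand is at most $Cr^{-(n+1)}$. By De Giorgi's blow-up theorem, for each $y\in\bd^*\Omega$ the inner integral converges to its value for a half-space. That value is $e_q$, because the slice of $B_r(y)$ at the height of $x$ then has area $P(\Omega;B_r(x))$. Thus $E_{\eps,g}(u_{\eps,\Omega})\to e_qP(\Omega)$. By the Lipschitz bound, the convergence is uniform on mass-compact sets of boundaries.

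Now let $\Phi$ be a mass continuous $(G,p)$-sweepout. On the double cover $\{(x,\Omega):\bd\Omega=\Phi(x)\}$ of its domain, the map $(x,\Omega)\mapsto u_{\eps,\Omega}$ is a $p$-family. Hence $\ell_p\leq(1+\delta)\omega_p^G$ by Theorem \ref{thm:wang}(ii).
\end{proof}

\begin{theorem}\label{thm:weyl}
$\lim_{p\to\infty}p^{-\frac1{l+1}}\ell_p(g)=a(l)\cV(g)^{\frac l{l+1}}$.
\end{theorem}

\begin{proof}
The upper bound follows from Lemma \ref{lem:upper} and Theorem \ref{thm:wang}(i). For the lower bound we use the Lusternik--Schnirelmann argument of \cite{LMN,GG2}.

Let $c_{\eps,p}(Q)$ and $c_{\eps,p}(\mathbb T)$ be the widths, without symmetry, of the cube $Q=[0,1]^{l+1}$ and the torus $\mathbb T=\R^{l+1}/\Z^{l+1}$. Put $b=\min\{1,\dist(\cdot,\bd Q)/\eps\}$. The truncation $u\mapsto\max\{-b,\min\{u,b\}\}$ is an odd continuous map $H^1(Q)\to H^1(\mathbb T)$, and it raises the energy by at most a constant $C$. So $c_{\eps,p}(Q)\geq c_{\eps,p}(\mathbb T)-C$. By \cite{GG1} (see \cite[Theorem 1.1]{Dey}), $\liminf_{\eps\to0}c_{\eps,p}(\mathbb T)$ is at least the $p$-width of $\mathbb T$. The Weyl law of \cite{LMN} now gives
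\begin{equation}\label{eq:cube}
\liminf_{\eps\to0}c_{\eps,p}(Q)\geq(a(l)-o(1))\,p^{\frac1{l+1}}\qquad\text{as }p\to\infty .
\end{equation}

Given $\delta>0$, choose finitely many disjoint sets $Q_i\subset M^{prin}/G$ as follows. Each $Q_i$ is $(1+\delta)$-bilipschitz diffeomorphic to a cube of side $r_i$. On $Q_i$, the function $\vartheta_g$ is within a factor $1+\delta$ of a constant $\vartheta_i$. The numbers $v_i=\vartheta_i^{(l+1)/l}r_i^{l+1}$ have sum $v\geq(1-C\delta)\cV(g)$. A function $u\in H$ induces functions $u_i$ on $Q$, and the co-area formula gives
\[
E_{\eps,g}(u)\geq(1-C\delta)\sum_i v_i^{\frac l{l+1}}E_{\eps/r_i}(u_i;Q).
\]
Take any $p$-family and put $p_i=\lfloor pv_i/v\rfloor$. The class $w^{p_i}$ vanishes on the closed set where $E_{\eps/r_i}(u_i;Q)\leq c_{\eps/r_i,p_i}(Q)-\delta$. Since $\sum p_i\leq p$ and $w^p\neq0$, these sets do not cover the domain. Evaluating at a point outside them and using \eqref{eq:cube}, we obtain
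\[
\liminf_{p\to\infty}p^{-\frac1{l+1}}\ell_p(g)\geq(1-C\delta)\,a(l)\sum_iv_i^{\frac l{l+1}}(v_i/v)^{\frac1{l+1}}=(1-C\delta)\,a(l)\,v^{\frac l{l+1}} .
\]
Let $\delta\to0$.
\end{proof}

\section{Deformations of $p$-families}\label{sec:deform}

\subsection{Deformation across a cube of metrics}
We start with a standard fact of Morse theory. The perturbation in its proof is that of Marino--Prodi \cite{MP}.

\begin{lemma}\label{lem:morse}
Let $F$ be a $C^2$ function on a separable Hilbert space, invariant under a linear isometric involution, and let $c>0$. Assume that every sequence with $F\leq c$ and $\nabla F\to0$ subconverges. Assume also that no critical point with $F\leq c$ is fixed by the involution, and that each has Fredholm Hessian and Morse index greater than $p$. Then every equivariant map from a finite free $\Z_2$-complex of dimension at most $p$ into $\{F<c\}$ is equivariantly homotopic, within $\{F<c\}$, to a map into $\{F<0\}$.
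\end{lemma}

\begin{proof}
The set $K$ of critical points with $F\leq c$ is compact and contains no fixed point. So there are smooth invariant functions $\varphi_1,\dots,\varphi_m$, bounded in $C^2$, whose gradients together with the range of the Hessian of $F$ span the whole space at each point of $K$. Put $F_a=F+\sum a_i\varphi_i$ with $a\in\R^m$ small.

The points of $\{F\leq c\}$ at which $\nabla F_a$ is small lie near $K$. Near $K$, the map $\nabla F_a$ is locally proper, its derivative has more than $p$ negative directions, and $(z,a)\mapsto\nabla F_a(z)$ is a submersion. The zero set of the last map is an $m$-dimensional $C^1$ manifold. By Sard's theorem, its projection to $\R^m$ has arbitrarily small regular values $a$. For such $a$, the function $F_a$ satisfies the Palais--Smale condition on $\{F\le c\}$. It has finitely many critical points there, all nondegenerate and of index greater than $p$.

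Choose regular values $c'$ and $c''$ of $F_a$ such that $\{F_a\leq c'\}$ contains the image of the given map and lies in $\{F<c\}$, and $\{F_a\leq c''\}\subset\{F<0\}$. Up to equivariant deformation, the first set is obtained from the second by attaching finitely many pairs of cells of dimension greater than $p$ (see \cite[Chapter I]{Chang}). Cellular approximation finishes the proof.
\end{proof}

Fix $g\in\Gamma^G$ and smooth $G$-invariant functions $\psi_1,\dots,\psi_L\geq0$. Set
\[
g_t:=e^{2\sum_jt_j\psi_j}g\quad\text{for }t\in[0,1]^L,\qquad T:=\{t\in[0,\tfrac12]^L:\max_jt_j=\tfrac12\}.
\]

\begin{proposition}\label{prop:key}
Let $c>\ell_p(g)$ and $A\geq c+1$. Suppose that there are no $t\in[0,1]^L$ and $V\in\cS_{p,A}(g_t)$ such that
\begin{equation}\label{eq:obst}
\spt V\cap\spt\psi_j\neq\emptyset\quad\text{and}\quad t_j(1-t_j)\,\|V\|(\psi_j)=0\qquad\text{for all }j .
\end{equation}
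Then for all small $\eps$ there are a $p$-family $u:Z\to H$ and an even continuous map $t:Z\to T$ with
\[E_{\eps,g_{t(z)}}(u(z))<c\qquad\text{for all }z\in Z.\]
\end{proposition}

\begin{proof}
For $\tau\in\R^L$ put $t_j(\tau)=1/(1+e^{-\tau_j})$. For small $\eta>0$, consider
\[
F(u,\tau):=E_{\eps,g_{t(\tau)}}(u)-\eta\sum_j\tau_j
\]
on $H\times\R^L$, with the involution $(u,\tau)\mapsto(-u,\tau)$. Write $E=E_{\eps,g_t}(u)$ and $D_j=\bd E/\bd t_j$. By \eqref{eq:conf}, $0\leq D_j\leq C_0E$ for a constant $C_0\geq1$ that depends only on $n$ and the $\psi_j$. Also
\[
\frac{\bd F}{\bd\tau_j}=t_j(1-t_j)D_j-\eta .
\]

{\bf Step 1.} {\it Compactness.}
Suppose that $F\leq c$ and $|\bd F/\bd\tau_j|\leq\eta/2$ for all $j$. Since $t_j(1-t_j)\leq e^{-|\tau_j|}$, we get $|\tau_j|\leq\log(2C_0E/\eta)$. Hence
\[
E\leq c+L\eta\log(2C_0E/\eta).
\]
For $\eta$ small, independently of $\eps$, this forces $E\leq c+1$, and then $\tau$ is bounded. By the Palais--Smale condition for $E$, every sequence with $F\leq c$ and $\nabla F\to0$ subconverges. Moreover, for small $\eps$ we have $E_{\eps,g_t}(0)>c+1$ for all $t$. So critical points with $F\leq c$ have $u\neq0$.

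{\bf Step 2.} {\it There are arbitrarily small $\eta$ such that, for all small $\eps$, every critical point with $F\leq c$ has index greater than $p$.}

Suppose not. Then for every small $\eta$ there are $\eps_k\to0$ and critical points $(u_k,\tau^k)$ with $F\leq c$ and index at most $p$. Each $u_k$ is a critical point of $E_{\eps_k,g_{t(\tau^k)}}$ of index at most $p$ in $H$, and its energy is at most $A$ by Step 1. In addition, $t_j(1-t_j)D_j=\eta$ at these points. Theorem \ref{thm:conv} gives $t^\eta\in[0,1]^L$ and $V_\eta\in\cS_{p,A}(g_{t^\eta})$ with
\[
n\,t_j^\eta(1-t_j^\eta)\,\|V_\eta\|(\psi_j)=\eta\qquad\text{for all }j .
\]
In particular, $\spt V_\eta$ meets every $\spt\psi_j$. Let $\eta\to0$. By Lemma \ref{lem:class}(ii) and the convergence of supports, a subsequential limit satisfies \eqref{eq:obst}. This is a contradiction.

{\bf Step 3.} {\it The deformation.}
Fix $c_0\in(\ell_p(g),c)$. For small $\eps$ there is a $p$-family $u_0:X\to H$ with $E_{\eps,g}\circ u_0<c_0$, where $X$ is a finite complex of dimension at most $p$. Put $\tau^0=-\eta^{-1/2}(1,\dots,1)$. Since $D_j\leq C_0E$,
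\[
F(u_0(x),\tau^0)\leq c_0\exp\big(C_0Le^{-\eta^{-1/2}}\big)+L\eta^{1/2}.
\]
Fix $\eta$ as in Step 2, so small that the right-hand side is less than $c$. Then let $\eps$ be small. Lemma \ref{lem:morse} gives an equivariant homotopy
\[
(u,\tau):X\times[0,1]\to\{F<c\}
\]
that starts at $(u_0,\tau^0)$ and ends in $\{F<0\}$.

Let $m:=\max_j\tau_j$, an even function on $X\times[0,1]$. It is negative on $X\times\{0\}$. It is positive on $X\times\{1\}$, because $\eta\sum_j\tau_j=E-F>0$ there. Put $Z:=\{m=0\}$. On $Z$ we have $t(\tau)\in T$ and
\[E=F+\eta\sum_j\tau_j\leq F<c .\]

It remains to check that $w^p\neq0$ on $Z/\Z_2$. This is the piercing property of the index of Fadell--Rabinowitz \cite{FR}. If $w^p$ vanished there, the Mayer--Vietoris sequence would give a class on $(X/\Z_2)\times[0,1]$ that equals $w^p$ on $\{m\leq0\}$ and $0$ on $\{m\geq0\}$. Its restrictions to the two ends would differ, which is impossible.
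\end{proof}

\subsection{Transport along paths of metrics}
The second deformation needs no index bound.

\begin{lemma}\label{lem:transport}
Let $g'\in\Gamma^G$, and put $\gamma_{t,\sigma}:=(1-\sigma)g_t+\sigma g'$ for $t\in T$ and $\sigma\in[0,1]$. Fix $\eps$ and $c$. Suppose that $\bd_\sigma E_{\eps,\gamma_{t,\sigma}}(u)<0$ whenever $u$ is a critical point of $E_{\eps,\gamma_{t,\sigma}}$ with energy $c$. If there are maps $u$ and $t$ as in the conclusion of Proposition \ref{prop:key}, then $c_{\eps,p}(g')<c$.
\end{lemma}

\begin{proof}
Write $E=E_{\eps,\gamma_{t,\sigma}}(u)$, and consider the set of $(t,\sigma,u)$ with $E=c$. On this set $\bd_\sigma E$ is bounded. By the hypothesis and the Palais--Smale condition, $\|\nabla E\|$ is bounded away from zero on the part where $\bd_\sigma E\geq0$. So for large $R$,
\[
\bd_\sigma E-R\|\nabla E\|^2<0\qquad\text{whenever }E=c .
\]
For each $z\in Z$, solve $du/d\sigma=-R\,\nabla E_{\eps,\gamma_{t(z),\sigma}}(u)$ on $[0,1]$ with initial value $u(z)$. The vector field is odd, continuous, and globally Lipschitz in $u$. So the solutions at $\sigma=1$ form a $p$-family. By the displayed inequality, the energy never reaches $c$ along a solution.
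\end{proof}

\section{Equidistribution in closed manifolds}\label{sec:closed}

\subsection{Monotonicity of the widths}
The next theorem assumes nothing about the metrics outside a residual set.

\begin{theorem}\label{thm:mono}
Let $\theta$ be a smooth $G$-invariant symmetric $2$-tensor and let $p\geq1$. Let $\cO\subset\Gamma^G$ be open, and let $\cD\subset\cO$ be residual in $\cO$. Suppose that
\begin{equation}\label{eq:hyp}
V[\theta]\leq-\|V\|(M)\qquad\text{for all }g\in\cD,\ A>0,\ V\in\cS_{p,A}(g).
\end{equation}
Then $s\mapsto\ell_p(g+s\theta)$ is non-increasing on every interval along which $g+s\theta\in\cO$.
\end{theorem}

\begin{proof}
Fix $g_*\in\cO$. It suffices to find a neighborhood $\cU'$ of $g_*$ and $s_0>0$ such that
\begin{equation}\label{eq:goal}
\ell_p(g+s\theta)\leq\ell_p(g)\qquad\text{for }g\in\cU',\ 0<s\leq s_0 .
\end{equation}
Put $A=\ell_p(g_*)+2$. Let $\cI(g)$ be the compact set of all nonzero $g$-stationary integral $G$-varifolds of mass at most $A$. Let $\cK$ be the set of limits of sequences $V_k\in\cS_{p,A}(g_k)$ with $g_k\in\cD$ and $g_k\to g_*$. By Lemma \ref{lem:class}(ii) and a diagonal argument, $\cK$ is a compact subset of $\cS_{p,A}(g_*)$.

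{\bf Step 1.} {\it Each $V\in\cK$ has a $G$-neighborhood $N_V$ of its support such that $V'[\theta]<0$ for all $V'\in\cI(g_*)$ supported in $N_V$.}

If $V=0$, take $N_V=\emptyset$. Otherwise write $V=\lim V_k$ as above, and let $\Sigma$ be a $G$-component of $V$. Take an open $G$-neighborhood $N$ of $\Sigma$ whose closure meets no other $G$-component. For large $k$, $\spt V_k$ misses $\bd N$. So the restriction of $V_k$ to $N$ lies in $\cS_{p,A}(g_k)$, and it converges to a positive multiple of $|\Sigma|$. By \eqref{eq:hyp}, $\Sigma[\theta]\leq-\Area(\Sigma)$.

By Lemma \ref{lem:class}(i), it follows that $V'[\theta]<0$ for every $V'\in\cI(g_*)$ supported in $\spt V$. Since $\cI(g_*)$ is compact, the same holds with a small neighborhood in place of $\spt V$.

{\bf Step 2.} {\it There are smooth $G$-invariant functions $\varphi_1,\dots,\varphi_L\geq0$, a constant $K>0$ and a convex neighborhood $\cU\subset\cO$ of $g_*$ with the following properties.}
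\begin{itemize}
\item[(a)] If $g\in\cD\cap\cU$ and $V\in\cS_{p,A}(g)$, then $\spt V\cap\spt\varphi_j=\emptyset$ for some $j$.
\item[(b)] If $g\in\cU$ and $V\in\cI(g)$, then $V[\theta]<K\|V\|(\varphi_j^2)$ for all $j$.
\item[(c)] If $g,g'\in\cU$, then $g'\leq2g$.
\end{itemize}

For $V\in\cK$, choose a smooth $G$-invariant $\varphi_V\geq0$ that vanishes near $\spt V$ and is positive outside $N_V$. The elements of $\cK$ whose support misses $\spt\varphi_V$ form an open subset of $\cK$ containing $V$. Finitely many of these subsets cover $\cK$. Let $\varphi_1,\dots,\varphi_L$ be the corresponding functions.

If (a) failed in every neighborhood of $g_*$, we would get an element of $\cK$ whose support meets every $\spt\varphi_j$. So (a) holds for small $\cU$. By Step 1, each $\|V\|(\varphi_j^2)$ is positive on the compact set $\{V\in\cI(g_*):V[\theta]\geq0\}$. This gives (b) at $g_*$ for large $K$. The strict inequality persists for nearby metrics by compactness. Finally, (c) holds for small $\cU$.

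{\bf Step 3.} {\it Deformation across the cube.}
Put $\psi_j=\beta\varphi_j^2$. Choose $\beta>0$, $0<s_0\leq n\beta/(2K)$ and an open neighborhood $\cU'$ of $g_*$ so small that, for all $g\in\cU'$,
\[
\ell_p(g)<A-1,\qquad g_t\in\cU\ \ (t\in[0,1]^L),\qquad g+s\theta\in\cU\ \ (0\leq s\leq s_0).
\]
For each $t$, the map $g\mapsto g_t$ is a homeomorphism of $\Gamma^G$. So the metrics $g\in\cU'$ with $g_t\in\cD$ for all $t\in\{0,1\}^L$ form a residual, hence dense, subset of $\cU'$. Since $\ell_p$ is continuous, it is enough to prove \eqref{eq:goal} for such $g$. Fix one, and fix $c\in(\ell_p(g),A-1)$.

Suppose that $t$ and $V\in\cS_{p,A}(g_t)$ satisfy \eqref{eq:obst}. Let $t'\in\{0,1\}^L$ be obtained from $t$ by replacing each $t_j\in(0,1)$ with $0$. For such $j$ we have $\|V\|(\psi_j)=0$, so $\varphi_j=0$ on $\spt V$. As $\varphi_j\geq0$, the function $\psi_j=\beta\varphi_j^2$ vanishes to third order there. By Lemma \ref{lem:class}(iii), $V\in\cS_{p,A}(g_{t'})$. But $g_{t'}\in\cD\cap\cU$ and $\spt V$ meets every $\spt\varphi_j$, which contradicts (a). Hence Proposition \ref{prop:key} applies.

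{\bf Step 4.} {\it Transport to $g+s\theta$.}
Let $0<s\leq s_0$ and $g'=g+s\theta$. The metrics $\gamma=\gamma_{t,\sigma}$ of Lemma \ref{lem:transport} lie in $\cU$. Given $t\in T$, choose $j$ with $t_j=\frac12$. By (c),
\[
\bd_\sigma\gamma=s\theta-\big(e^{2\sum_it_i\psi_i}-1\big)g\ \leq\ s\theta-\psi_jg\ \leq\ s\theta-\tfrac12\psi_j\gamma .
\]
By (b) and the choice of $s_0$, every $V\in\cI(\gamma)$ therefore satisfies
\begin{equation}\label{eq:neg}
V[\bd_\sigma\gamma]\leq sV[\theta]-\frac{n\beta}2\|V\|(\varphi_j^2)<0 .
\end{equation}
Suppose that the hypothesis of Lemma \ref{lem:transport} failed along a sequence $\eps_k\to0$. Theorem \ref{thm:conv} would then give $(t,\sigma)\in T\times[0,1]$ and $V\in\cI(\gamma_{t,\sigma})$ of mass $c>0$ with $V[\bd_\sigma\gamma]\geq0$. This contradicts \eqref{eq:neg}. So $c_{\eps,p}(g+s\theta)<c$ for all small $\eps$. Letting $c\downarrow\ell_p(g)$ proves \eqref{eq:goal}.
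\end{proof}

\subsection{Proofs of the main theorems}
Fix a countable set $\Theta$ of smooth $G$-invariant symmetric $2$-tensors that is $C^0$-dense among the continuous $G$-invariant ones. In the next lemma, $M$ may have boundary.

\begin{lemma}\label{lem:HB}
Let $g\in\Gamma^G$, and let $\mathcal M$ be a set of $G$-invariant hypersurfaces of finite positive area. Suppose that for each $\theta\in\Theta$ with $\Lambda_g(\theta)>0$ there is $\Sigma\in\mathcal M$ with $\Sigma[\theta]\geq-\Area(\Sigma)$. Then some sequence in $\mathcal M$ is equidistributed.
\end{lemma}

\begin{proof}
Averaging $\theta$ over $G$ changes neither side of \eqref{eq:equi}, so we consider only invariant tensors. The functionals $\Sigma[\,\cdot\,]/\Area(\Sigma)$, $\Sigma\in\mathcal M$, are uniformly bounded. We claim that $\Lambda_g$ lies in their weak$^*$ closed convex hull.

Otherwise there is a continuous $\theta$ with $\Lambda_g(\theta)>\sup_{\mathcal M}\Sigma[\theta]/\Area(\Sigma)$. All these functionals take the value $n$ at $g$. So we may subtract a multiple of $g$, rescale and approximate, to obtain $\theta\in\Theta$ with $\Lambda_g(\theta)>0$ and $\sup_{\mathcal M}\Sigma[\theta]/\Area(\Sigma)<-1$. This contradicts the hypothesis.

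By the claim and rational approximation of coefficients, there are finite lists $P_k$ of elements of $\mathcal M$, with repetitions and with total area $a_k$, such that $a_k^{-1}\sum_{\Sigma\in P_k}\Sigma[\theta]\to\Lambda_g(\theta)$ for all $\theta$. Write down $N_1$ copies of $P_1$, then $N_2$ copies of $P_2$, and so on, where $N_ka_k\geq k(1+a_{k+1})$. An initial segment of this sequence consists of complete lists and one incomplete list. The total area tends to infinity, and the share of the incomplete list tends to zero. This gives \eqref{eq:equi}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For $\theta\in\Theta$, let $\mathcal B_\theta$ be the set of $g\in\Gamma^G$ such that $\Lambda_g(\theta)>0$ and
\[
V[\theta]<-\|V\|(M)\qquad\text{for all integers $p,A\ge1$ and all nonzero }V\in\cS_{p,A}(g).
\]
For fixed $p$ and $A$, this condition is open in $g$ by Lemma \ref{lem:class}(ii). So $\mathcal B_\theta$ is a $G_\delta$ set.

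Suppose that $\mathcal B_\theta$ is dense in a nonempty open set $\cO$. Then $\cD:=\mathcal B_\theta\cap\cO$ is residual in $\cO$. Take $g\in\cD$ and $s_1>0$ with $g+s\theta\in\cO$ for $0\leq s\leq s_1$. By Theorem \ref{thm:mono}, $\ell_p(g+s\theta)\leq\ell_p(g)$ for all such $s$ and all $p$. By Theorem \ref{thm:weyl}, $\cV(g+s\theta)\leq\cV(g)$. This contradicts \eqref{eq:dV}, since $\Lambda_g(\theta)>0$. So each $\mathcal B_\theta$ is nowhere dense.

Let $g\notin\bigcup_{\theta\in\Theta}\mathcal B_\theta$, and let $\theta\in\Theta$ satisfy $\Lambda_g(\theta)>0$. Then some nonzero $V\in\cS_{p,A}(g)$ has $V[\theta]\geq-\|V\|(M)$. One of its $G$-components $\Sigma$ satisfies $\Sigma[\theta]\geq-\Area(\Sigma)$. Lemma \ref{lem:HB} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:closing}]
Suppose there are two exceptional values. After changing $g$ and rescaling $\psi$, we may assume that they are $0$ and $1$. Take $L=1$ and $\psi_1=\psi$.

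Suppose that $t$ and $V\in\cS_{p,A}(g_t)$ satisfy \eqref{eq:obst}. Then $t\notin\{0,1\}$, so $\psi=0$ on $\spt V$. Since $\psi\geq0$, also $d\psi=0$ there. Hence the $G$-components of $V$ are minimal for $g$. One of them meets $\spt\psi$, which is impossible.

So Proposition \ref{prop:key} applies for all $p$ and all $c>\ell_p(g)$. Here $T=\{\frac12\}$, and we get $\ell_p(e^\psi g)\leq\ell_p(g)$ for all $p$. Since $\cV(e^\psi g)>\cV(g)$, this contradicts Theorem \ref{thm:weyl}.
\end{proof}

\section{Equidistribution of $G$-invariant FBMHs}\label{sec:fb}

We now assume \eqref{ddag}. As in \cite{Wang}, we regard $M$ as a domain in a closed $G$-manifold $\widetilde M$, and we extend invariant tensors invariantly. FBMHs are smooth, and their boundary may be empty. They are \emph{almost properly embedded} unless we say otherwise, which means that their interior may touch $\bd M$.

We need a variant of a lemma of A.~P.~Morse \cite{Morse}.

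\begin{lemma}\label{lem:sard}
Let $f(s,z)$ be smooth on an open subset of $\R\times\R^k$, and let $\omega$ be a real function on an interval. Let $I$ be the set of $s$ such that $\omega'(s)$ exists and is positive and, for some $z$,
\[
f(s,z)=\omega(s),\qquad\bd_zf(s,z)=0,\qquad\bd_sf(s,z)\leq0 .
\]
Then $I$ has measure zero.
\end{lemma}

\begin{proof}
There are countably many submanifolds $S$ such that each zero of $\bd_zf$ is a zero of infinite order of $(\bd_zf)|_S$ for some $S$. To see this, start with the whole domain. On a given $S$, the zeros of finite order lie in countably many hypersurfaces of $S$, namely regular zero sets of partial derivatives in local charts. Now use induction on the dimension.

By Sard's theorem, we may discard the critical values of all the functions $s|_S$. For each remaining $s\in I$, choose $z$ as in the statement and $S$ as above. Near $(s,z)$, the manifold $S$ has coordinates $(s,y)$ with $y\in\R^d$. At the chosen point $(s,y(s))$, the function $h=f|_S$ satisfies $\bd_sh\leq0$, and $\bd_yh$ vanishes to infinite order.

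Suppose that $I$ is not null. By countable decomposition, there are $\delta>0$ and a set $I'\subset I$ of positive outer measure with two properties. The points $(s,y(s))$, $s\in I'$, lie in one compact coordinate box. Also, $\omega(s')-\omega(s)\geq\delta(s'-s)$ for $s<s'$ in $I'$.

Cut the box into cubes of side $r$. One of them contains two of our points with $s'-s\geq c\,r^{d+1}$, where $c>0$ does not depend on $r$. Move from $(s,y(s))$ to $(s',y(s'))$, first in $s$ and then in $y$. Taylor's theorem gives
\[
\omega(s')-\omega(s)=h(s',y(s'))-h(s,y(s))\leq Cr(s'-s)+Cr^{d+2}\leq C'r(s'-s).
\]
For small $r$ this is a contradiction.
\end{proof}

\begin{proposition}\label{prop:fb}
Let $\theta\in\Theta$ and $\Lambda_g(\theta)>0$. Every neighborhood of $g$ in $\Gamma^G$ contains a nonempty open set of metrics, each of which admits a properly embedded $G$-invariant FBMH $\Sigma$ with $\Sigma[\theta]>0$.
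\end{proposition}

\begin{proof}
{\bf Step 1.} {\it For arbitrarily small $s>0$, the metric $g+s\theta$ admits a $G$-invariant FBMH with $\Sigma[\theta]>0$.}

Suppose this fails for all $s\in(0,s_1]$. By \eqref{eq:dV}, we may decrease $s_1$ so that $\cV(g+s_1\theta)>\cV(g)$. By Theorem \ref{thm:wang}(i), there is $p$ such that $\omega(s):=\omega_p^G(g+s\theta)$ satisfies $\omega(s_1)>\omega(0)$. Comparing masses shows that $\omega$ is Lipschitz. So $\omega'>0$ on a set of positive measure. For each $s$, Theorem \ref{thm:wang}(iii) gives a tuple $(s,\{m_i,\Sigma_i\})$ with $\omega(s)=\sum m_i\Area(\Sigma_i)$.

Around each tuple we perform the usual Lyapunov--Schmidt reduction (see \cite{White,ACS}). The hypersurfaces of $\widetilde M$ near $\Sigma_i$ with boundary in $\bd M$ are graphs of small $C^{2,\alpha}$ sections of the normal bundle. The equations for a FBMH form a smooth Fredholm problem in $s$ and the section. Its linearization is the self-adjoint Jacobi operator with its Robin boundary condition. Solving modulo the kernels gives a smooth family of hypersurfaces $\Sigma_i(s,z)$, where $z$ ranges over a ball in the sum of the kernels. Put
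\[f(s,z):=\sum_im_i\Area_{g+s\theta}(\Sigma_i(s,z)).\]
Every nearby tuple with the same multiplicities belongs to this family. At the corresponding point, the first variation formula gives
\[
f=\omega(s),\qquad\bd_zf=0,\qquad\bd_sf=\tfrac12\sum_im_i\,\Sigma_i(s,z)[\theta]\leq0 .
\]
The space of tuples is second countable in the smooth topology, so countably many such families contain all the tuples. By Lemma \ref{lem:sard}, the set $\{\omega'>0\}$ is null. This is a contradiction.

{\bf Step 2.} {\it Persistence.}
We perturb as in \cite{IMN,GLWZ}. Rename the metric from Step 1 as $g$, and let $\Sigma$ be its FBMH. The set where the interior of $\Sigma$ touches $\bd M$ is compact, $G$-invariant and disjoint from $\bd\Sigma$. Take a $G$-equivariant diffeomorphism $\phi$ of $\widetilde M$, close to the identity, that pushes $\bd M$ weakly outward, strictly along the touching set, and is the identity near $\bd\Sigma$. Then $\phi^{-1}(\Sigma)$ is a properly embedded FBMH in $(M,\phi^*g)$, and the inequality $\Sigma[\theta]>0$ is preserved. So we may assume that $\Sigma$ is properly embedded.

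Choose a smooth function $\varphi$ with $\varphi=0$, $d\varphi=0$ and $\nabla^2\varphi(\nu,\nu)=2$ on $\Sigma$. Averaging over $G$ makes it invariant. In the metric $e^{2\delta\varphi}g$, the hypersurface $\Sigma$ is still a FBMH, and its Jacobi spectrum is shifted by $2n\delta$. So it is nondegenerate for small $\delta>0$.

By the implicit function theorem, every metric near $e^{2\delta\varphi}g$ has a unique FBMH near $\Sigma$. It is properly embedded and satisfies the same strict inequality. If the metric is $G$-invariant, then so is this hypersurface, by uniqueness.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:boundary}]
Fix $\theta\in\Theta$. Consider the metrics $g$ that either have $\Lambda_g(\theta)\leq0$ or admit a properly embedded $G$-invariant FBMH with $\Sigma[\theta]>0$. By Proposition \ref{prop:fb}, they contain an open dense subset of $\Gamma^G$. Passing to a $G$-component, we may take $\Sigma$ to be $G$-connected. Intersecting over $\theta\in\Theta$ and applying Lemma \ref{lem:HB} gives an equidistributed sequence for generic $g$.

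It remains to prove \eqref{eq:bdry}. By averaging and approximation, we may assume that $f$ is smooth and $G$-invariant. In the normal collar of $\bd M$, with outward coordinate $r$, let $Y$ be a $G$-invariant vector field equal to $f\,\bd_r$ near $\bd M$. Let $\phi_s$ be its flow, and put $\theta=\mathcal L_Yg$. For a FBMH, the first variation formula gives $\Sigma[\theta]=2\int_{\bd\Sigma}f$.

The collar is an equivariant product, so almost every point of $\bd M$ lies on a principal orbit of $\widetilde M$. Since $\cV(\phi_s^*g)=\int_{\phi_s(M)}\vartheta_g^{1/l}$, formula \eqref{eq:dV} gives
\[
\frac{l+1}{2l}\,\cV(g)\,\Lambda_g(\theta)=\int_{\bd M}f\,\vartheta_g^{1/l}\,d\mH^n .
\]
Substituting this $\theta$ into \eqref{eq:equi} proves \eqref{eq:bdry}.
\end{proof}

\end{document}
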